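\documentclass{amsart}
\usepackage[margin=3.5cm]{geometry}
\usepackage{amssymb}
\usepackage{enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Conformal eigenvalues and nonlinear spectra]{The conformal spectrum of the Laplacian bounds the volume spectrum and the spectrum of the $p$-Laplacian}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the min-max widths of a closed $n$-dimensional Riemannian manifold of unit volume satisfy $\omega_k^2\leq\frac{n}{2\pi(n-1)}\Lambda_k$ for all $k$, where $\Lambda_k$ is the $k$-th conformal eigenvalue of the Laplacian. No curvature assumption is needed, and the bound on $\omega_k$ is optimal up to the factor $\frac{n}{n-1}$. We also determine the conformal variational eigenvalues of the $p$-Laplacian for $2\leq p\leq n$: they equal $\Lambda_k^{p/2}$ up to explicit factors depending only on $p$. This equivalence fails for all other $p$. The proofs use the Morse index of critical points in place of a decomposition of the manifold. As applications, we bound the widths by the conformal volume and show that $\omega_k^2\leq 8k$ on every two-sphere of unit area.
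\end{abstract}
\maketitle

\section{Introduction and statement of the main results}

Let $(M,g)$ be a compact connected Riemannian manifold of dimension $n\geq2$ and volume $|M|_g$. For $p>1$, the equation
$$
-{\rm div}(|\nabla u|^{p-2}\nabla u)=\mu|u|^{p-2}u\quad{\rm in\ }M,
$$
with the Neumann condition if $\partial M\ne\emptyset$, has a sequence of {\it variational eigenvalues}
$$
0=\mu^g_{1,p}<\mu^g_{2,p}\leq\mu^g_{3,p}\leq\cdots.
$$
When $M$ is closed, a similar min-max procedure for the area of hypersurfaces gives the {\it widths} $\omega_1(M,g)\leq\omega_2(M,g)\leq\cdots$, which form the {\it volume spectrum}. Gromov \cite{Gr} proposed to view both sequences as nonlinear analogues of the spectrum of the Laplacian. The widths have since become a central tool in the theory of minimal hypersurfaces, see \cite{LMN,MN}.

Upper bounds for these spectra have followed a common pattern. Korevaar \cite{Kor} proved that the normalized eigenvalues of the Laplacian are bounded in each conformal class $[g]$. As in \cite{CE,CP}, we set
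$$
\tilde\mu^g_{k,p}:=\sup\left\{\mu^{g'}_{k,p}|M|_{g'}^{\frac pn}:g'\in[g]\right\},\qquad \Lambda_k([g]):=\tilde\mu^g_{k+1,2}.
$$
Thus $\Lambda_k([g])$ corresponds to the $k$-th {\it positive} eigenvalue of the Laplacian. For closed $M$, Hassannezhad \cite{H} showed that
\begin{equation}\label{hass}
\Lambda_k([g])\leq A_nV([g])^{\frac2n}+B_nk^{\frac2n},
\end{equation}
where $V([g])$ is the infimum of the volumes of the metrics in $[g]$ with ${\rm Ric}\geq-(n-1)$. Colbois and Provenzano \cite{CP} obtained, for $1<p\leq n$,
\begin{equation}\label{cp}
\tilde\mu^g_{k,p}\leq A_{p,n}V([g])^{\frac pn}+B_{p,n}k^{\frac pn}.
\end{equation}
For the widths, after \cite{BS,GL,Gr,Gu,Lio,Sa}, Wang \cite{W} proved
\begin{equation}\label{wang}
\omega_k(M,g)\leq C_n\left(V([g])^{\frac1n}+k^{\frac1n}\right)|M|_g^{\frac{n-1}n}.
\end{equation}

Inequalities \eqref{cp} and \eqref{wang} are not deduced from \eqref{hass}. Each is proved by adapting the metric decomposition behind \eqref{hass} to a new problem. This gives large constants, and it does not apply to the sharp bounds for the Laplacian, which are proved by other means. Colbois and Provenzano suggested, as an informal principle, that estimates obtained for the Laplacian by a certain decomposition should persist for the $p$-Laplacian. We show that {\it every} conformal upper bound for the Laplacian, however it is proved, passes to both nonlinear spectra with the same index and with explicit constants.

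Our first main result concerns the volume spectrum.

\begin{thm}\label{main}
Let $(M,g)$ be a closed connected Riemannian manifold of dimension $n\geq2$. Then, for all $k\geq1$,
\begin{equation}\label{main_ineq}
\omega_k(M,g)\leq\sqrt{\frac{n}{2\pi(n-1)}\,\Lambda_k([g])}\ |M|_g^{\frac{n-1}{n}}.
\end{equation}
\end{thm}

On the round sphere with $k=1$, the right-hand side of \eqref{main_ineq} is at most $\frac n{n-1}$ times the left-hand side (Remark \ref{sharp}). In particular, the constant is asymptotically sharp as $n\to\infty$. One cannot replace $\Lambda_k([g])$ by the normalized eigenvalue of $g$ itself, as two spheres joined by a thin neck show.

Our second main result identifies the best conformal upper bound for the $p$-Laplacian, in each conformal class and for each index, up to a factor depending only on $p$.

\begin{thm}\label{main_2}
Let $(M,g)$ be a compact connected Riemannian manifold of dimension $n\geq2$, with smooth or empty boundary, and let $2\leq p\leq n$. Then, for all $k\geq1$,
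\begin{equation}\label{main_ineq_2}
\frac{4}{p^2}\,\Lambda_k([g])\leq\left(\tilde\mu^g_{k+1,p}\right)^{\frac2p}\leq(p-1)\,\Lambda_k([g]).
\end{equation}
\end{thm}

The new part of \eqref{main_ineq_2} is the upper bound. The lower bound comes from a well-known monotonicity in $p$ (Lemma \ref{mono}), which also gives $(\tilde\mu^g_{k+1,p})^{2/p}\leq4p^{-2}\Lambda_k([g])$ for $1<p<2$.

The range $2\leq p\leq n$ is exactly the one in which the two conformal spectra are equivalent. For $p>n$ we have $\tilde\mu^g_{2,p}=+\infty$ by \cite{Ma}. For $p<2$ we prove the following.

\begin{thm}\label{main_3}
Let $n\geq2$. There are closed connected $n$-dimensional manifolds $(M_m,g_m)$ such that, for every $1<p<2$,
$$
\lim_{m\to\infty}\frac{(\tilde\mu^{g_m}_{2,p})^{2/p}}{\Lambda_1([g_m])}=0.
$$
\end{thm}

By the upper bounds above, \eqref{cp} and \eqref{wang} both follow from \eqref{hass}. We can also use the conformal volume $V_c([g])=\inf_NV_c(N,[g])$ of Li and Yau, where $V_c(N,[g])$ is defined through conformal maps to $\mathbb S^N$. On closed manifolds one has $\Lambda_1([g])\leq nV_c([g])^{2/n}$ by \cite{EI,LY}, and $\Lambda_k([g])\leq C_{n,N}(kV_c(N,[g]))^{2/n}$ by \cite{Kok}. This gives the following corollary.

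\begin{cor}\label{cor1}
Let $(M,g)$ be closed and connected. Then
\begin{equation}\label{liyau}
\omega_1(M,g)\leq\frac{n}{\sqrt{2\pi(n-1)}}\,V_c([g])^{\frac1n}|M|_g^{\frac{n-1}n},
\end{equation}
and $\omega_k(M,g)\leq C'_{n,N}(kV_c(N,[g]))^{1/n}|M|_g^{(n-1)/n}$ for all $k\geq1$. Moreover, for $2\leq p\leq n$,
\begin{equation}\label{liyau_p}
\mu^g_{2,p}|M|_g^{\frac pn}\leq\big((p-1)n\big)^{\frac p2}V_c([g])^{\frac pn}.
\end{equation}
\end{cor}

For $3\leq n\leq7$, min-max theory provides a smooth closed embedded minimal hypersurface of area at most $\omega_1(M,g)$, see \cite{GL,MN}. Its area is therefore bounded by the right-hand side of \eqref{liyau}. Inequality \eqref{liyau_p} should be compared with Matei's bound \cite{Ma}, which involves $V_c(N,[g])$ and a factor $(N+1)^{p/2-1}$.

In dimension two, it is known that $\Lambda_k=8\pi k$ on the sphere \cite{KNPP} and $\Lambda_k=4\pi(2k+1)$ on the projective plane \cite{Ka}. On an orientable surface of genus $\gamma$, the Yang--Yau inequality \cite{YY} gives $\Lambda_1\leq8\pi\lfloor\frac{\gamma+3}2\rfloor$. We deduce the following.

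\begin{cor}\label{cor2}
Let $(M,g)$ be a closed connected surface and let $k\geq1$.
\begin{enumerate}[i)]
\item If $M$ is a sphere, then $\omega_k(M,g)^2\leq8k|M|_g$.
\item If $M$ is a projective plane, then $\omega_k(M,g)^2\leq(8k+4)|M|_g$.
\item If $M$ is orientable of genus $\gamma$, then $\omega_1(M,g)^2\leq8\lfloor\frac{\gamma+3}2\rfloor|M|_g$.
\end{enumerate}
\end{cor}

For comparison, the Weyl law on surfaces reads $\omega_k^2\sim\pi k|M|_g$, see \cite{CM,LMN}, and the bound of \cite{GL} is $\omega_1^2\leq220^2(\gamma+1)|M|_g$. The widths of a surface are sums of lengths of closed geodesics \cite{CM}, so i) also implies Rotman's bound \cite{Ro} for the shortest closed geodesic on a two-sphere, with $\sqrt{8|M|_g}$ in place of $\sqrt{32|M|_g}$.

We now describe the method. A min-max over a $k$-dimensional family produces a critical point of Morse index at most $k$. Its second variation is a Schr\"odinger form, and a form of index at most $k$ is bounded from below in terms of $\Lambda_k([g])$ (Proposition \ref{key}). For Theorem \ref{main_2} we test this bound with a constant function. For Theorem \ref{main} we use the Allen--Cahn approximation of the area, as in \cite{GG,Gua}, taking as potential the square of the Gaussian isoperimetric profile $q$. The identity $qq''=-1$, familiar from the work of Bobkov \cite{Bo} and of Bakry and Ledoux \cite{BL}, turns the index bound into a differential inequality for the min-max level as a function of the Allen--Cahn parameter. This inequality can be integrated explicitly.

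Section \ref{pre} contains the definitions and two standard lemmas. Section \ref{forms} treats quadratic forms of bounded index. The three theorems are proved in Section \ref{proofs}. Appendix \ref{appendix} explains how to pass from families of functions to families of hypersurfaces.

\section{Preliminaries and notation}\label{pre}

Unless otherwise stated, integrals, gradients and the norms $\|\cdot\|_r$ of $L^r(M)$ refer to $g$. We write $\Delta={\rm div}\nabla$ and $\Lambda_k=\Lambda_k([g])$. The {\it index} of a quadratic form is the largest dimension of a subspace on which it is negative definite.

The Krasnoselskii genus of a compact symmetric set $F\subset W^{1,p}(M)\setminus\{0\}$ is the least $\ell$ for which there is an odd continuous map $F\to\mathbb R^\ell\setminus\{0\}$. Let $\Gamma_k$ be the class of such sets of genus at least $k$. Then
\begin{equation}\label{minmax}
\mu^g_{k,p}:=\inf_{F\in\Gamma_k}\max_{u\in F}\frac{\int_M|\nabla u|^p}{\int_M|u|^p}.
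\end{equation}
By the Borsuk--Ulam theorem, the image of an odd continuous map $\mathbb S^k\to W^{1,p}(M)\setminus\{0\}$ belongs to $\Gamma_{k+1}$.

For closed $M$, let $\mathcal C$ be the space of sets $E\subset M$ of finite perimeter $P(E)$, with the distance $|E\triangle E'|_g$. We denote by $P(E;\cdot)$ the perimeter measure. The quotient of $\mathcal C$ by $E\mapsto M\setminus E$ is the space $\mathcal Z$ of mod $2$ boundaries with the flat topology. Let $\xi\in H^1(\mathcal Z;\mathbb Z_2)$ be the class of this double cover. A {\it $k$-sweepout} is a continuous map $\Phi$ from a finite complex to $\mathcal Z$ such that $\Phi^*\xi^k\neq0$, and which has no concentration of mass:
$$
\lim_{\varrho\to0}\ \sup_{\theta,x}P(\Phi(\theta);B(x,\varrho))=0.
$$
The width $\omega_k(M,g)$ is the infimum of $\sup_\theta P(\Phi(\theta))$ over all $k$-sweepouts, see \cite{LMN,MN}. A continuous map $\mathbb S^k\to\mathcal C$ without concentration of mass, which sends antipodal points to complementary sets, induces a $k$-sweepout on $\mathbb{RP}^k$.

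The first lemma goes back to Lindqvist \cite{Lin} in the case of the first Dirichlet eigenvalue.

\begin{lem}\label{mono}
If $1<s<p$, then $s(\mu^g_{k,s})^{1/s}\leq p(\mu^g_{k,p})^{1/p}$.
\end{lem}
\begin{proof}
The map $u\mapsto v=|u|^{p/s-1}u$ is odd and continuous from $W^{1,p}(M)\setminus\{0\}$ to $W^{1,s}(M)\setminus\{0\}$, so it does not decrease the genus. By H\"older's inequality, $s\|\nabla v\|_s/\|v\|_s\leq p\|\nabla u\|_p/\|u\|_p$.
\end{proof}

The second lemma is the finite-dimensional case of the classical index estimate for min-max critical points, see \cite{LS}.

\begin{lem}\label{morse}
Let $X$ be a finite-dimensional manifold with a smooth free involution, and let $F$ be an invariant Morse function on $X$. Set $c:=\inf_\sigma\max F\circ\sigma$, where $\sigma$ runs over the equivariant continuous maps $\mathbb S^k\to X$. If $\{F\leq c'\}$ is compact for some $c'>c$, then $F$ has a critical point of index at most $k$ at the level $c$.
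\end{lem}
\begin{proof}
Suppose not, and pass to the quotient by the involution. For small $\varepsilon>0$, the set $\{F\leq c+\varepsilon\}$ retracts by deformation onto $\{F\leq c-\varepsilon\}$ with cells of dimension greater than $k$ attached. Hence every map $\mathbb{RP}^k\to\{F\leq c+\varepsilon\}$ is homotopic to a map into $\{F\leq c-\varepsilon\}$. Lifting the homotopy contradicts the definition of $c$.
\end{proof}

\section{Quadratic forms of bounded index and conformal eigenvalues}\label{forms}

Conformal geometry enters the proofs of Theorems \ref{main} and \ref{main_2} through the next proposition. For $\phi=1$ it bounds the integral of a potential in terms of the number of negative eigenvalues. Estimates of this type are due to \cite{GNY,GNS}. For their relation with $\Lambda_k$, see \cite{KNPP2} on surfaces and \cite{V} in higher dimension. We need a version for arbitrary $\phi$, and we give a direct proof. We read $\frac n{n-2}$ as $\infty$ when $n=2$.

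\begin{prop}\label{key}
Let $\alpha,W\in C^\infty(M)$ with $\alpha>0$. If $n=2$, assume also that $M$ is closed and $\alpha=1$. Suppose that the form
$$
Q(\phi):=\int_M\alpha|\nabla\phi|^2-W\phi^2
$$
has index at most $k$, where $k\geq1$. Then, for all $\phi\in C^\infty(M)$,
\begin{equation}\label{key_ineq}
Q(\phi)\geq-\Lambda_k\|\alpha\phi^2\|_{\frac n{n-2}}.
\end{equation}
\end{prop}
\begin{proof}
Suppose that \eqref{key_ineq} fails. Then there is $L>\Lambda_k$ such that
$$
\Theta(\phi):=Q(\phi)+L\|\alpha\phi^2\|_m
$$
takes a negative value. Here $m=\frac n{n-2}$ if $n\geq3$, and $m$ is any sufficiently large finite number if $n=2$. The functional $\Theta$ is coercive and weakly lower semicontinuous on $\{\phi\in W^{1,2}(M):\|\phi\|_2=1\}$. It therefore has a minimizer $\phi\geq0$ on this set, with $\Theta(\phi)=-\tau<0$. Put
$$
N:=\|\alpha\phi^2\|_m,\qquad\rho:=\alpha\phi^2/N,
$$
so that $\int_M\rho^m=1$. The Euler--Lagrange equation is
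\begin{equation}\label{EL}
-{\rm div}(\alpha\nabla\phi)-W\phi+L\alpha\rho^{m-1}\phi=-\tau\phi,
\end{equation}
with the Neumann condition on $\partial M$. The nonlinear term is non-negative, so $\phi$ is a subsolution of a linear equation with smooth coefficients, and hence is bounded. By elliptic regularity, the strong maximum principle and Hopf's lemma, $\phi$ is positive and smooth.

Multiplying \eqref{EL} by $\phi f^2$ and integrating by parts, we find for all smooth $f$
\begin{equation}\label{ground}
Q(\phi f)=N\int_M\left(\rho|\nabla f|^2-L\rho^mf^2\right)-\tau\int_M\phi^2f^2.
\end{equation}
The metric $\hat g:=\rho^{2m/n}g$ has volume element $\rho^mdv_g$ and unit volume. Let $\mathcal H$ be the span of its first $k+1$ Laplace eigenfunctions. By the definition of $\Lambda_k$,
\begin{equation}\label{low}
\int_M\rho^{\frac{m(n-2)}n}|\nabla f|^2\leq\Lambda_k\int_M\rho^mf^2\qquad\text{for all }f\in\mathcal H.
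\end{equation}
If $n\geq3$, the weight on the left is $\rho$. Then \eqref{ground} shows that $Q$ is negative definite on $\phi\mathcal H$, a contradiction.

If $n=2$, we evaluate \eqref{EL} at a maximum point of $\phi$ and get $L(\max\rho)^{m-1}\leq\max W$. Hence $\max\rho\leq L/\Lambda_k$ when $m$ is large, and \eqref{ground} and \eqref{low} give the same contradiction.
\end{proof}

For the $p$-Laplacian we need weights which are not smooth (for closed manifolds, see also \cite{V}).

\begin{cor}\label{rough}
Let $n\geq3$, $|M|_g=1$ and $c>0$, and let $\alpha\in L^{\frac n{n-2}}(M)$ be non-negative. If the form $\int_M\alpha|\nabla\phi|^2-c\phi^2$ has index at most $k$ on $C^1(M)$, then $c\leq\Lambda_k\|\alpha\|_{\frac n{n-2}}$.
\end{cor}
\begin{proof}
We view $M$ as a domain in a closed manifold and fix vector fields $X_i$ which span every tangent space. Let $\Phi_z$ be the time-one flow of $\sum z_iX_i$. Let $\Psi_t$ be the flow of a vector field pointing into $M$ along $\partial M$. Define
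$$
S_t\phi:=\int\phi\circ\Phi_z\circ\Psi_t\ \eta_t(z)\,dz,
$$
where $\eta_t$ is a smooth probability density supported in $\{|z|\leq t\}$, and so close to the origin that $\Phi_z(\Psi_t(M))\subset M$ on its support. The operator $S_t$ has a smooth non-negative kernel. As $t\to0$, the maps $\Phi_z\circ\Psi_t$ tend to the identity in $C^1$. Hence $S_t$ tends strongly to the identity on $L^2(M)$, and
$$
|\nabla S_t\phi|^2\leq(1+o(1))S_t(|\nabla\phi|^2),\qquad\|S_t^*\alpha\|_{\frac n{n-2}}\leq(1+o(1))\|\alpha\|_{\frac n{n-2}}.
$$

Fix $\varepsilon\in(0,c)$. We claim that, for small $t$, the form
$$
\int_M(S_t^*\alpha+\varepsilon)|\nabla\phi|^2-(c-\varepsilon)\phi^2
$$
has index at most $k$. Indeed, suppose that it is negative at a smooth $\phi$ with $\|\phi\|_2=1$. Then $\|\nabla\phi\|_2^2\leq c/\varepsilon$, so $\|S_t\phi-\phi\|_2=o(1)$ uniformly in $\phi$, by Rellich's theorem. Therefore
$$
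\int_M\alpha|\nabla S_t\phi|^2\leq(1+o(1))(c-\varepsilon)<c\int_M(S_t\phi)^2.
$$
Thus $S_t$ maps negative subspaces injectively to negative subspaces of the original form, and the claim follows. We conclude by applying Proposition \ref{key} with $\phi=1$ and letting first $t\to0$ and then $\varepsilon\to0$.
\end{proof}

\section{Proof of Theorems \ref{main}, \ref{main_2} and \ref{main_3}}\label{proofs}

We define the normalized Gaussian isoperimetric profile $q$ on $(-a,a)$, where $a=\sqrt{\pi/2}$, by
$$
q\left(\int_0^se^{-t^2/2}dt\right)=e^{-s^2/2},\qquad s\in\mathbb R,
$$
and we extend it by zero to $\mathbb R$. It is even and continuous, and
\begin{equation}\label{q}
q(0)=1,\qquad qq''=-1\ \text{ on }(-a,a),\qquad\int_{\mathbb R}q=\sqrt\pi.
\end{equation}

\begin{proof}[Proof of Theorem \ref{main}]
By scaling we may assume that $|M|_g=1$. We fix $L>\Lambda_k$, $\lambda_0>L$ and $\delta\in(0,1)$, and we set
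$$
\beta:=1-\frac2n,\qquad c:=\frac L{1+\beta}=\frac{nL}{2(n-1)},\qquad G_\lambda(y):=2\lambda y-Ly^\beta,
$$
with the convention $y^0=1$ for all $y\geq0$.

Since $q^2$ is not $C^2$ at $\pm a$, we first regularize it. Let $\chi:\mathbb R\to[0,1]$ be smooth, equal to $0$ on $(-\infty,\delta/2]$ and to $1$ on $[\delta,\infty)$. Let $r$ solve
$$
r''=-\frac{\chi(r)}r,\qquad r(0)=1,\quad r'(0)=0.
$$
The function $r$ is smooth, even and concave. It coincides with $q$ near $0$, is affine near $\pm\infty$, and has exactly two zeros $\pm a_\delta$. In particular, $r^2$ grows quadratically and has a bounded second derivative. Where $r>0$ we have $(r')^2=2\int_r^1\chi(t)t^{-1}dt\leq-2\log r$, while $(q')^2=-2\log q$. Comparing the inverse functions, we see that $r\geq q$ on $[-a,a]$. Hence $r^2\geq q^2$ on $\mathbb R$.

For $u\in W^{1,2}(M)$ and $\lambda\in[L,\lambda_0]$ we define
$$
y(u):=\int_Mr(u)^2,\qquad F_\lambda(u):=\int_M|\nabla u|^2+\lambda y(u).
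$$

\noindent{\bf Step 1 (critical points of index at most $k$).} We claim that every critical point $u$ of $F_\lambda$ of index at most $k$ satisfies
\begin{equation}\label{crit}
F_\lambda(u)\geq G_\lambda(y(u))-\lambda\delta^2.
\end{equation}
In this step $r,r',r''$ are evaluated at $u$. The equation for $u$ is $\Delta u=\lambda rr'$, so $u$ is smooth. The maximum principle gives $|u|\leq a_\delta$, that is, $0\leq r\leq1$. One half of the second variation at $u$ is
$$
Q(\phi)=\int_M|\nabla\phi|^2+\lambda\left(rr''+(r')^2\right)\phi^2.
$$
Multiplying the equation by $rr'$ and integrating, we get
$$
\int_M\left(rr''+(r')^2\right)|\nabla u|^2+\lambda r^2(r')^2=0.
$$
We take $\phi=r(u)$ and subtract this identity from $Q(\phi)$. Since $rr''=-\chi(r)$,
\begin{equation}\label{test}
Q(r(u))=\int_M\chi(r)\left(|\nabla u|^2-\lambda r^2\right)\leq\int_M|\nabla u|^2-\lambda y(u)+\lambda\delta^2.
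\end{equation}
On the other hand, Proposition \ref{key} and the bound $r^2\leq1$ give
$$
Q(r(u))\geq-L\|r^2\|_{\frac n{n-2}}\geq-Ly(u)^\beta.
$$
Together with \eqref{test}, this proves \eqref{crit}.

\medskip
\noindent{\bf Step 2 (reduction to finite dimension).} Let $\mathcal H_j$ be the span of the first $j$ Laplace eigenfunctions of $g$. Let $B$ be a quadratic form on $\mathcal H_j$ with
\begin{equation}\label{B}
0\leq B(u)\leq j^{-1}\|u\|_2^2.
\end{equation}
We claim that the following holds for all large $j$, all such $B$ and all $\lambda\in[L,\lambda_0]$. If $u$ is a critical point of $F_\lambda+B$ on $\mathcal H_j$, with index at most $k$ and value at most $\lambda_0$, then
\begin{equation}\label{crit_2}
(F_\lambda+B)(u)\geq G_\lambda(y(u))-2\lambda\delta^2.
\end{equation}

Otherwise there are counterexamples $(u_j,\lambda_j,B_j)$ with $j\to\infty$. The functions $u_j$ are bounded in $W^{1,2}(M)$. Along a subsequence, $\lambda_j\to\lambda$, and $u_j\to u$ weakly in $W^{1,2}(M)$, strongly in $L^2(M)$ and almost everywhere. Since $(r^2)''$ is bounded, the first and second variations at $u_j$ converge on each fixed $\mathcal H_i$ to those of $F_\lambda$ at $u$. The union of the $\mathcal H_i$ is dense in $W^{1,2}(M)$, so $u$ is a critical point of $F_\lambda$ of index at most $k$. Moreover, $y(u_j)\to y(u)$ and $F_\lambda(u)\leq\liminf F_{\lambda_j}(u_j)$. This contradicts \eqref{crit}.

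We fix such a $j$, with $j>k$ and $j^{-1}<L-\Lambda_k$. For $u\ne0$, the linear map $B\mapsto dB(u)\in\mathcal H_j^*$ is onto. By the parametric transversality theorem, for each $\lambda$ the function $F_\lambda+B$ is Morse on $\mathcal H_j\setminus\{0\}$ for almost every $B$. By Fubini's theorem, we can fix $B$ satisfying \eqref{B} for which this holds for almost every $\lambda\in[L,\lambda_0]$. We call these values of $\lambda$ {\it good}.

\medskip
\noindent{\bf Step 3 (a differential inequality).} We define
$$
f(\lambda):=\inf_\sigma\max_{\mathbb S^k}\,(F_\lambda+B)\circ\sigma,
$$
where $\sigma$ runs over the odd continuous maps $\mathbb S^k\to\mathcal H_j\setminus\{0\}$. We differentiate this level with respect to $\lambda$, in the spirit of Struwe's monotonicity trick \cite{St}.

We have $r(t)^2=1-t^2+O(t^4)$ and $\mu^g_{k+1,2}+j^{-1}<\lambda$. Taking for $\sigma$ a small sphere in $\mathcal H_{k+1}$, we find
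$$
f(\lambda)<\lambda=(F_\lambda+B)(0).
$$
The sublevel sets of $F_\lambda+B$ below the level $\lambda$ are compact subsets of $\mathcal H_j\setminus\{0\}$, and $0\leq y\leq1$ on them. It follows that $f$ is non-decreasing and $1$-Lipschitz, and that Lemma \ref{morse} applies at every good value.

Let $\lambda$ be a good value at which $f$ is differentiable, and let $\lambda_i\neq\lambda$ be good values tending to $\lambda$. By Lemma \ref{morse}, $F_{\lambda_i}+B$ has a critical point $u_i$ of index at most $k$ at the level $f(\lambda_i)$. A subsequence converges to a critical point $u\neq0$ of $F_\lambda+B$, of index at most $k$ and at the level $f(\lambda)$. Since $u$ is non-degenerate, the implicit function theorem shows that the $u_i$ eventually lie on a smooth branch of critical points through $u$. The derivative at $\lambda$ of the critical value along this branch is $y(u)$. Therefore $f'(\lambda)=y(u)$, and \eqref{crit_2} becomes
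\begin{equation}\label{ode}
f(\lambda)\geq G_\lambda(f'(\lambda))-2\lambda\delta^2\qquad\text{for almost every }\lambda\in[L,\lambda_0].
\end{equation}

\medskip
\noindent{\bf Step 4 (integration).} For $0<z\leq1$ and $\lambda\geq L$ we set
$$
h(z):=c\left(z^{-1}-z^\beta\right),\qquad b(\lambda):=\min_{0<z\leq1}\left(\lambda z+h(z)\right).
$$
The function $h$ is non-negative and strictly convex, and $-h'$ decreases from $+\infty$ to $L$. Thus the minimum is attained at the unique $z=z(\lambda)$ with $-h'(z)=\lambda$, and we have $b'(\lambda)=z$ and $b(L)=L$. The identity $h+zh'=-Lz^\beta$ gives, at this point,
$$
\lambda z-Lz^\beta=h(z)\geq0,\qquad b(\lambda)=G_\lambda(z).
$$
In particular, for $y\geq z$ we have $G_\lambda'(y)\geq2\lambda-Lz^{\beta-1}\geq\lambda$.

Let $d:=f-b$, so that $d(L)<0$. At almost every point where $d'>0$, inequality \eqref{ode} gives
$$
d\geq G_\lambda(f')-G_\lambda(b')-2\lambda\delta^2\geq\lambda d'-2\lambda\delta^2.
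$$
Hence $d'\leq\max\{d,0\}/\lambda+2\delta^2$ almost everywhere. By Gronwall's lemma,
$$
d(\lambda_0)\leq2\delta^2\lambda_0\log(\lambda_0/L).
$$
We choose $\delta$ so small that the right-hand side is less than $1$. Taking $z=\sqrt{c/\lambda_0}$ in the definition of $b$, we also have $b(\lambda_0)\leq2\sqrt{c\lambda_0}$.

Recall that $B\geq0$ and $r^2\geq q^2$. We have proved that for every $\lambda_0>L$ there is an odd continuous map $\theta\mapsto u_\theta$ from $\mathbb S^k$ to $C^\infty(M)$ with
\begin{equation}\label{AC}
\int_M|\nabla u_\theta|^2+\lambda_0q(u_\theta)^2\leq2\sqrt{c\lambda_0}+1\qquad\text{for all }\theta\in\mathbb S^k.
\end{equation}

\medskip
\noindent{\bf Step 5 (conclusion).} Let $T(t):=\frac2{\sqrt\pi}\int_0^tq$ and $w_\theta:=T(u_\theta)$. The family $w_\theta$ is odd, and $|w_\theta|\leq1$ by \eqref{q}. From \eqref{AC} and the arithmetic-geometric mean inequality,
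$$
\int_M|\nabla w_\theta|=\frac2{\sqrt\pi}\int_Mq(u_\theta)|\nabla u_\theta|\leq2\sqrt{\frac c\pi}+\frac1{\sqrt{\pi\lambda_0}}.
$$
For every $\varepsilon>0$ there is $C_\varepsilon$ with $1-|T|\leq\varepsilon+C_\varepsilon q^2$. So \eqref{AC} also shows that $\int_M(1-|w_\theta|)\to0$ as $\lambda_0\to\infty$, uniformly in $\theta$. Proposition \ref{sweep} now gives
$$
\omega_k(M,g)\leq\sqrt{\frac c\pi}=\sqrt{\frac{nL}{2\pi(n-1)}}.
$$
Letting $L\to\Lambda_k$, we obtain \eqref{main_ineq}.
\end{proof}

\begin{rem}\label{sharp}
On the unit sphere, $\omega_1=|\mathbb S^{n-1}|$, and $\Lambda_1=n|\mathbb S^n|^{2/n}$ by \cite{EI}. By the log-convexity of the Gamma function,
$$
\frac{|\mathbb S^{n-1}|}{|\mathbb S^n|}=\frac{\Gamma(\frac{n+1}2)}{\sqrt\pi\,\Gamma(\frac n2)}\geq\sqrt{\frac{n-1}{2\pi}}.
$$
The right-hand side of \eqref{main_ineq} equals $n|\mathbb S^n|/\sqrt{2\pi(n-1)}$, which is therefore at most $\frac n{n-1}\omega_1$. This also shows that, at fixed volume, the round metric maximizes $\omega_1$ in its conformal class up to the factor $\frac n{n-1}$. We do not know the best constant in \eqref{main_ineq} for fixed $n$.
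\end{rem}

For Theorem \ref{main_2}, the useful choice is to normalize in $L^2(M)$ rather than in $L^p(M)$. The potential in the second variation is then constant.

\begin{proof}[Proof of Theorem \ref{main_2}]
The lower bound follows from Lemma \ref{mono}, and the case $p=2$ is trivial. Let $2<p\leq n$. Since $g$ is arbitrary in its conformal class, it is enough to assume $|M|_g=1$ and prove that $(\mu^g_{k+1,p})^{2/p}\leq(p-1)\Lambda_k$.

\medskip
\noindent{\bf Step 1 (critical points).} Let $\mathcal H_j\subset C^\infty(M)$ be increasing finite-dimensional spaces of dimension greater than $k$, whose union is dense in $C^1(M)$. Let $X_j$ be the unit sphere of $\mathcal H_j$ for the $L^2$ norm. The functional $J(u):=\frac1p\int_M|\nabla u|^p$ is $C^2$ on $\mathcal H_j$. We set
$$
c_j:=\inf_\sigma\max_{\mathbb S^k}\,pJ\circ\sigma,
$$
where $\sigma$ runs over the odd continuous maps $\mathbb S^k\to X_j$. On $X_j$ we have $\|u\|_p\geq1$, so \eqref{minmax} shows that the $c_j$ decrease to a limit $c\geq\mu^g_{k+1,p}>0$.

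We approximate $J|_{X_j}$ in $C^2$ by even Morse functions, apply Lemma \ref{morse} and pass to the limit. This gives a critical point $u_j$ of $J|_{X_j}$ of index at most $k$, with $\int_M|\nabla u_j|^p=c_j$. Its Lagrange multiplier is $c_j$. Hence the Hessian of $J|_{X_j}$ at $u_j$ is the restriction to the tangent space of
$$
H(\phi,\psi):=J''(u_j)[\phi,\psi]-c_j\int_M\phi\psi.
$$
By homogeneity, $H(u_j,\psi)=(p-2)c_j\int_Mu_j\psi$ for $\psi\in\mathcal H_j$. Thus $u_j$ is $H$-orthogonal to the tangent space and $H(u_j,u_j)>0$, so $H$ has index at most $k$ on all of $\mathcal H_j$.

Let $\alpha_j:=(p-1)|\nabla u_j|^{p-2}$. Since $J''(u_j)[\phi,\phi]\leq\int_M\alpha_j|\nabla\phi|^2$, the form
$$
Q_j(\phi):=\int_M\alpha_j|\nabla\phi|^2-c_j\phi^2
$$
also has index at most $k$ on $\mathcal H_j$.

\medskip
\noindent{\bf Step 2 (passage to the limit).} We have $\|\alpha_j\|_{\frac p{p-2}}=(p-1)c_j^{1-2/p}$. Along a subsequence, $\alpha_j$ converges weakly in $L^{\frac p{p-2}}(M)$ to some $\alpha\geq0$. On each fixed $\mathcal H_i$, the forms $Q_j$ converge to $\int_M\alpha|\nabla\phi|^2-c\phi^2$. By density, this form has index at most $k$ on $C^1(M)$. Since $p\leq n$, Corollary \ref{rough} and H\"older's inequality give
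$$
c\leq\Lambda_k\|\alpha\|_{\frac n{n-2}}\leq\Lambda_k\|\alpha\|_{\frac p{p-2}}\leq(p-1)\Lambda_kc^{1-\frac2p}.
$$
Hence $(\mu^g_{k+1,p})^{2/p}\leq c^{2/p}\leq(p-1)\Lambda_k$.
\end{proof}

The manifolds of Theorem \ref{main_3} are modelled on the replacement product of a hypercube with an expander, see \cite{RVW}. We use the following case of the decomposition theorem \cite[Theorem 2.1]{H}, see also \cite[Section 3]{CP}. Let $\varsigma$ be a finite non-atomic measure on a compact metric space $X$ in which every ball of radius $\varrho\leq1$ is covered by $N$ balls of radius $\varrho/2$. Then there are sets $A_1,A_2$ with $\varsigma(A_i)\geq c_N\varsigma(X)$ such that one of the following holds:
\begin{enumerate}[a)]
\item the $A_i$ are annuli of outer radius at most $1$, which remain disjoint when the inner radii are halved and the outer radii doubled;
\item the $\varrho_0$-neighborhoods of the $A_i$ are disjoint, where $\varrho_0>0$ is a universal constant.
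\end{enumerate}

\begin{proof}[Proof of Theorem \ref{main_3}]
In this proof, $c$ and $C$ denote positive constants independent of $m$. Let $m\to\infty$ along even integers, and fix $3$-regular expander graphs on $\{1,\dots,m\}$. For $x\in\{0,1\}^m$, let $x^i$ be obtained by changing the $i$-th coordinate. We form a $4$-regular graph on $\{0,1\}^m\times\{1,\dots,m\}$ as follows. We join $(x,i)$ to $(x,j)$ when $i$ and $j$ are adjacent in the expander, and we join $(x,i)$ to $(x^i,i)$ by an edge {\it of type $i$}.

Let $Y$ be $\mathbb S^n$ with four disjoint balls removed, with a fixed metric for which the boundary components have disjoint collars isometric to $\mathbb S^{n-1}\times[0,1]$. We obtain $(M_m,g_m)$ by gluing copies of $Y$ along the graph. Each edge gives a neck $\mathbb S^{n-1}\times[-1,1]$. The geometry is bounded uniformly in $m$, and the volume is $v_m=m2^m|Y|$.

\medskip
\noindent{\bf Step 1 (the Laplacian).} Let $u$ be a function on the graph with mean zero. Let $\mathcal E$ be the sum of its squared differences along the edges, and let $\bar u(x)$ be the mean of $u(x,\cdot)$. The expander property gives $\sum_{x,i}|u(x,i)-\bar u(x)|^2\leq C\mathcal E$. By the triangle inequality, $\sum_{x,i}|\bar u(x)-\bar u(x^i)|^2\leq C\mathcal E$. The Poincar\'e inequality on the hypercube then gives $\sum_x\bar u(x)^2\leq C\mathcal E$. Hence $\sum u^2\leq Cm\mathcal E$.

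We apply this to the averages of a function on the copies of $Y$, and use the Poincar\'e inequality on unions of two adjacent copies. This gives $\mu^{g_m}_{2,2}\geq c/m$, so
\begin{equation}\label{lower}
\Lambda_1([g_m])\geq c\,v_m^{2/n}/m.
\end{equation}

\medskip
\noindent{\bf Step 2 (the $p$-Laplacian).} Let $g\in[g_m]$ have unit volume. We claim that, for large $m$,
\begin{equation}\label{upper}
\mu^g_{2,p}\leq C\,v_m^{p/n}/m.
\end{equation}
We use two facts. First, by \eqref{minmax}, $\mu^g_{2,p}$ is at most the larger Rayleigh quotient of two non-zero functions whose product vanishes. Second, by H\"older's inequality and conformal invariance,
\begin{equation}\label{holder}
\int_{M_m}|\nabla_gu|^pdv_g\leq\left(\int_{M_m}|\nabla_{g_m}u|^ndv_{g_m}\right)^{\frac pn},
\end{equation}
also for vector-valued $u$.

Let $u_i$ be equal to $2x_i-1$ on the copies lying over $x$, except on the necks of type $i$, across which it varies linearly. The gradients of $u_1,\dots,u_m$ have disjoint supports, so \eqref{holder} gives $\sum_i\int|\nabla_gu_i|^pdv_g\leq v_m^{p/n}$. Let $t_i$ be the smaller of $|\{u_i=1\}|_g$ and $|\{u_i=-1\}|_g$. Using the positive and negative parts of each $u_i$ and summing, we get
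$$
\mu^g_{2,p}\sum_it_i\leq v_m^{p/n}.
$$
This proves \eqref{upper} if $\sum_it_i\geq m/10$.

Otherwise, define $x^*\in\{0,1\}^m$ by choosing in each coordinate the side of larger volume. The mean Hamming distance from $x$ to $x^*$ with respect to $dv_g$ is at most $\sum_it_i+1\leq m/8$, where the term $1$ accounts for the necks. Let $U$ be the union of the copies of $Y$ lying over the Hamming ball of center $x^*$ and radius $m/4$. By the inequalities of Markov and Hoeffding,
$$
|U|_g\geq\frac12,\qquad|U|_{g_m}\leq e^{-m/8}v_m.
$$
We apply the decomposition theorem to the distance of $g_m$ and the restriction of $dv_g$ to $U$. In case a), the usual radial cut-off functions of the annuli have $n$-energy at most $C$. In case b), the functions $\max\{0,1-{\rm dist}_{g_m}(\cdot,A_i\cap U)/\varrho_0\}$ have $n$-energy at most $C|U|_{g_m}$. In both cases we have two functions whose product vanishes, each equal to $1$ on a set of $g$-volume at least $c$. By \eqref{holder},
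$$
\mu^g_{2,p}\leq C\left(1+e^{-m/8}v_m\right)^{\frac pn},
$$
which implies \eqref{upper}.

By \eqref{lower} and \eqref{upper}, the ratio in the statement is at most $Cm^{1-2/p}$. This tends to zero since $p<2$.
\end{proof}

\appendix
\section{From families of functions to sweepouts}\label{appendix}

The following proposition is a form of the comparison between Allen--Cahn and Almgren--Pitts widths due to Guaraco \cite{Gua} and to Gaspar and Guaraco \cite{GG}; see also \cite{Dey}. We include a proof which works for all $n\geq2$ and does not depend on the choice of a potential.

\begin{prop}\label{sweep}
Let $(M,g)$ be closed and connected, and let $K>0$. Suppose that for every $\delta>0$ there is an odd family $(w_\theta)_{\theta\in\mathbb S^k}$ in $W^{1,1}(M)$, continuous in $L^1(M)$, such that for all $\theta$
$$
|w_\theta|\leq1,\qquad\int_M|\nabla w_\theta|\leq2K,\qquad\int_M(1-|w_\theta|)\leq\delta.
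$$
Then $\omega_k(M,g)\leq K$.
\end{prop}

We first show that small subsets of $\mathcal C$ can be contracted at a small cost in perimeter. For $E\in\mathcal C$ we fix a Morse function $f:M\to(0,1)$ whose level sets are all $P(E;\cdot)$-null. To find one, embed $M$ in a Euclidean space. Almost every linear function is Morse on $M$. Since $P(E;\cdot)$ has no atoms, Fubini's theorem shows that, for almost every linear $f$, the set $\{(x,x'):f(x)=f(x')\}$ is null for $P(E;\cdot)\otimes P(E;\cdot)$. It remains to normalize the range of $f$.

For $E'\in\mathcal C$ and $s\in[0,1]$ we set
$$
H^E_s(E'):=\left(E\cap\{f<s\}\right)\cup\left(E'\cap\{f\geq s\}\right).
$$
This set depends continuously on $(s,E')$. It goes from $E'$ to $E$, and its distance from $E$ does not increase with $s$.

\begin{lem}\label{contract}
For all $E\in\mathcal C$ and $\eta>0$ there is $\varrho>0$ such that $P(H^E_s(E'))\leq P(E')+\eta$ for all $s$, whenever $|E\triangle E'|_g<\varrho$.
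\end{lem}
\begin{proof}
By lower semicontinuity it is enough to treat regular values $s$ of $f$. Let $\varepsilon:=\eta/6$. Choose $\tau>0$ such that $P(E;\{t-\tau\leq f\leq t\})<\varepsilon$ for all $t$. Choose a neighborhood $U$ of the critical points of $f$ in which every level set has area less than $\varepsilon$. Let $X:=\zeta\nabla f/|\nabla f|$, where $\zeta:M\to[0,1]$ is smooth, equals $1$ outside $U$ and vanishes near the critical points.

Let $v$ be the characteristic function of $E\triangle E'$, and let $v^-$ be its trace on $\{f=s\}$ from the side $\{f<s\}$. We apply the Gauss--Green formula on $\{f<s\}$ to $v$ and the vector field $\max\{0,1-(s-f)/\tau\}X$. This gives
$$
\int_{\{f=s\}}v^-\leq P(E';\{s-\tau<f<s\})+2\varepsilon+C\varrho,
$$
with $C$ independent of $s$ and $E'$. Consequently,
\begin{align*}
P(H^E_s(E'))&\leq P(E;\{f<s\})+P(E';\{f\geq s\})+\int_{\{f=s\}}v^-\\
&\leq P(E')+P(E;\{f<s\})-P(E';\{f\leq s-\tau\})+2\varepsilon+C\varrho.
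\end{align*}
There are only finitely many distinct open sets $\{f<t\}$ with $t\in\tau\mathbb Z$. By lower semicontinuity, if $\varrho$ is small then $P(E';\{f<t\})\geq P(E;\{f<t\})-\varepsilon$ for all of them. Choosing such a $t$ in $[s-2\tau,s-\tau]$, we obtain $P(H^E_s(E'))\leq P(E')+5\varepsilon+C\varrho$. It is now enough to require $C\varrho\leq\varepsilon$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{sweep}]
Fix $\eta\in(0,1)$ and let $K':=K/(1-\eta)$. The set $\mathcal K:=\{E\in\mathcal C:P(E)\leq K'\}$ is compact. By Lemma \ref{contract} and a finite covering of $\mathcal K$, for every $R>0$ there is $R'\in(0,R)$ with the following property. For each $E_0\in\mathcal K$, one of the homotopies $H^E$ contracts the ball of center $E_0$ and radius $2R'$ in $\mathcal C$, inside the ball of radius $R$, and increases perimeters by at most $\eta$. We set $R_k:=1$ and $R_{j-1}:=R_j'$ for $j=k,\dots,1$.

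Take the family $w_\theta$ for some $\delta<\eta R_0/4$. By the coarea formula, for each $\theta$ there is $t$ with $|t|<1-\eta$ such that $E_\theta:=\{w_\theta>t\}$ belongs to $\mathcal K$. Pointwise we have
$$
|2\cdot{\bf 1}_{E_\theta}-1-w_\theta|\leq\frac2\eta(1-|w_\theta|).
$$
We take a symmetric triangulation of $\mathbb S^k$. We choose $E_\theta$ in this way at one vertex of each antipodal pair, and assign the complement to the other vertex. Any two vertices satisfy
$$
|E_\theta\triangle E_{\theta'}|_g\leq\frac{2\delta}\eta+\frac12\|w_\theta-w_{\theta'}\|_1.
$$
If the triangulation is fine enough, this is less than $R_0$ for vertices of a common simplex.

We now extend the map over the skeleta. We require that the image of each $j$-simplex lies within distance $R_j$ of the set assigned to one of its vertices, and consists of sets of perimeter at most $K'+j\eta$. Suppose that this has been done for $j-1$. The image of the boundary of a $j$-simplex then lies within distance $R_{j-1}+R_0\leq2R_{j-1}$ of the set assigned to any of its vertices. We extend the map over the simplex by the corresponding contraction, and over the antipodal simplex by taking complements.

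We obtain a continuous equivariant map $\mathbb S^k\to\mathcal C$ with perimeters at most $K'+k\eta$. The perimeter measure of each set in its image is bounded by the sum of a fixed non-atomic measure and the area measures of at most $k$ level sets, taken from a fixed finite list of Morse functions. Hence there is no concentration of mass, and $\omega_k(M,g)\leq K'+k\eta$. We conclude by letting $\eta\to0$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BL} D. Bakry and M. Ledoux. L\'evy--Gromov's isoperimetric inequality for an infinite dimensional diffusion generator. {\it Invent. Math.} 123 (1996).

\bibitem{BS} F. Balacheff and S. Sabourau. Diastolic and isoperimetric inequalities on surfaces. {\it Ann. Sci. \'Ec. Norm. Sup\'er.} 43 (2010).

\bibitem{Bo} S. G. Bobkov. An isoperimetric inequality on the discrete cube, and an elementary proof of the isoperimetric inequality in Gauss space. {\it Ann. Probab.} 25 (1997).

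\bibitem{CM} O. Chodosh and C. Mantoulidis. The $p$-widths of a surface. {\it Publ. Math. IH\'ES} 137 (2023).

\bibitem{CE} B. Colbois and A. El Soufi. Extremal eigenvalues of the Laplacian in a conformal class of metrics: the ``conformal spectrum''. {\it Ann. Global Anal. Geom.} 24 (2003).

\bibitem{CP} B. Colbois and L. Provenzano. Conformal upper bounds for the eigenvalues of the $p$-Laplacian. arXiv:2010.06172.

\bibitem{Dey} A. Dey. A comparison of the Almgren--Pitts and the Allen--Cahn min-max theory. {\it Geom. Funct. Anal.} 32 (2022).

\bibitem{EI} A. El Soufi and S. Ilias. Immersions minimales, premi\`ere valeur propre du laplacien et volume conforme. {\it Math. Ann.} 275 (1986).

\bibitem{GG} P. Gaspar and M. A. M. Guaraco. The Allen--Cahn equation on closed manifolds. {\it Calc. Var. Partial Differential Equations} 57 (2018).

\bibitem{GL} P. Glynn-Adey and Y. Liokumovich. Width, Ricci curvature, and minimal hypersurfaces. {\it J. Differential Geom.} 105 (2017).

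\bibitem{GNS} A. Grigor'yan, N. Nadirashvili and Y. Sire. A lower bound for the number of negative eigenvalues of Schr\"odinger operators. {\it J. Differential Geom.} 102 (2016).

\bibitem{GNY} A. Grigor'yan, Y. Netrusov and S.-T. Yau. Eigenvalues of elliptic operators and geometric applications. {\it Surveys in Differential Geometry} IX (2004).

\bibitem{Gr} M. Gromov. Dimension, non-linear spectra and width. In {\it Geometric aspects of functional analysis}, Lecture Notes in Math. 1317, Springer, 1988.

\bibitem{Gua} M. A. M. Guaraco. Min-max for phase transitions and the existence of embedded minimal hypersurfaces. {\it J. Differential Geom.} 108 (2018).

\bibitem{Gu} L. Guth. Minimax problems related to cup powers and Steenrod squares. {\it Geom. Funct. Anal.} 18 (2009).

\bibitem{H} A. Hassannezhad. Conformal upper bounds for the eigenvalues of the Laplacian and Steklov problem. {\it J. Funct. Anal.} 261 (2011).

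\bibitem{Ka} M. Karpukhin. Index of minimal spheres and isoperimetric eigenvalue inequalities. {\it Invent. Math.} 223 (2021).

\bibitem{KNPP} M. Karpukhin, N. Nadirashvili, A. V. Penskoi and I. Polterovich. An isoperimetric inequality for Laplace eigenvalues on the sphere. {\it J. Differential Geom.} 118 (2021).

\bibitem{KNPP2} M. Karpukhin, N. Nadirashvili, A. V. Penskoi and I. Polterovich. Conformally maximal metrics for Laplace eigenvalues on surfaces. arXiv:2003.02871.

\bibitem{Kok} G. Kokarev. Conformal volume and eigenvalue problems. {\it Indiana Univ. Math. J.} 69 (2020).

\bibitem{Kor} N. Korevaar. Upper bounds for eigenvalues of conformal metrics. {\it J. Differential Geom.} 37 (1993).

\bibitem{LS} A. C. Lazer and S. Solimini. Nontrivial solutions of operator equations and Morse indices of critical points of min-max type. {\it Nonlinear Anal.} 12 (1988).

\bibitem{LY} P. Li and S.-T. Yau. A new conformal invariant and its applications to the Willmore conjecture and the first eigenvalue of compact surfaces. {\it Invent. Math.} 69 (1982).

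\bibitem{Lin} P. Lindqvist. On non-linear Rayleigh quotients. {\it Potential Anal.} 2 (1993).

\bibitem{Lio} Y. Liokumovich. Families of short cycles on Riemannian surfaces. {\it Duke Math. J.} 165 (2016).

\bibitem{LMN} Y. Liokumovich, F. C. Marques and A. Neves. Weyl law for the volume spectrum. {\it Ann. of Math.} 187 (2018).

\bibitem{MN} F. C. Marques and A. Neves. Existence of infinitely many minimal hypersurfaces in positive Ricci curvature. {\it Invent. Math.} 209 (2017).

\bibitem{Ma} A.-M. Matei. Conformal bounds for the first eigenvalue of the $p$-Laplacian. {\it Nonlinear Anal.} 80 (2013).

\bibitem{RVW} O. Reingold, S. Vadhan and A. Wigderson. Entropy waves, the zig-zag graph product, and new constant-degree expanders. {\it Ann. of Math.} 155 (2002).

\bibitem{Ro} R. Rotman. The length of a shortest closed geodesic and the area of a $2$-dimensional sphere. {\it Proc. Amer. Math. Soc.} 134 (2006).

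\bibitem{Sa} S. Sabourau. Volume of minimal hypersurfaces in manifolds with nonnegative Ricci curvature. {\it J. Reine Angew. Math.} 731 (2017).

\bibitem{St} M. Struwe. The existence of surfaces of constant mean curvature with free boundaries. {\it Acta Math.} 160 (1988).

\bibitem{V} D. Vinokurov. Eigenvalue optimization in higher dimensions and $p$-harmonic maps. arXiv:2601.17896.

\bibitem{W} Z. Wang. Conformal upper bounds for the volume spectrum. {\it Geom. Funct. Anal.} 31 (2021).

\bibitem{YY} P. C. Yang and S.-T. Yau. Eigenvalues of the Laplacian of compact Riemann surfaces and minimal submanifolds. {\it Ann. Scuola Norm. Sup. Pisa} 7 (1980).

\end{thebibliography}

\end{document}
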